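\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Kobayashi completeness in $\C^2$]{Bounded pseudoconvex Lipschitz domains in $\C^2$\\ are Kobayashi complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded pseudoconvex domain in $\C^2$ with Lipschitz boundary is complete for the Kobayashi distance. This settles the completeness problem for smoothly bounded pseudoconvex domains in dimension two, with no assumption on the type. In dimension three the answer is known to be negative. The regularity is sharp on the H\"older scale: for every $\alpha<1$ we construct an incomplete bounded pseudoconvex domain in $\C^2$ with $C^{0,\alpha}$ boundary. We also prove that bounded pseudoconvex balanced domains in $\C^2$ with H\"older continuous Minkowski function are complete.
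\end{abstract}

\maketitle

\section{Introduction}

Is the Kobayashi distance $k_\Omega$ of a smoothly bounded pseudoconvex domain $\Omega\subset\C^n$ complete? This long-standing question is Problem 7.5.1 of the list \cite{List}; see also \cite{JP}. The best previous results are the following.

\begin{itemize}
\item Completeness holds for strongly pseudoconvex domains (Graham \cite{Gr}) and for domains of finite type in $\C^2$ (Bedford--Forn\ae ss \cite{BF}; see also Catlin \cite{Ca}).
\item Edigarian \cite{E2} recently proved completeness for domains of finite type in every dimension. In the same paper he constructed an incomplete smoothly bounded pseudoconvex domain in $\C^3$.
\item Jarnicki and Pflug \cite{JP91} constructed incomplete bounded pseudoconvex balanced domains with continuous Minkowski function in $\C^n$, $n\ge3$. Edigarian \cite{E1} did so in $\C^2$.
\item Bounded pseudoconvex Lipschitz domains are hyperconvex, and hence taut (Demailly \cite{De}). Tautness is weaker than completeness.
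\end{itemize}

These results leave the question open in $\C^2$, even for $C^\infty$ boundaries. We answer it.

\begin{mainthm}\label{A}
Every bounded pseudoconvex domain in $\C^2$ with Lipschitz boundary is Kobayashi complete. In particular, this holds for every smoothly bounded pseudoconvex domain in $\C^2$.
\end{mainthm}

Complete domains are pseudoconvex. So a bounded Lipschitz domain in $\C^2$ is Kobayashi complete if and only if it is a domain of holomorphy.

We prove a more precise statement. Suppose that, in local holomorphic coordinates $(z,w)$ centered at $p\in\partial\Omega$, the domain is given by
\begin{equation}\label{local}
\re w>G(z,\im w),\qquad |G(z,y)-G(z',y')|\le C|z-z'|^\alpha+A|y-y'|,
\end{equation}
where $0<\alpha\le1$ and $A\ge0$. Call $p$ \emph{admissible} if this can be arranged with
\begin{equation}\label{angle}
\arctan A<\frac{\pi\alpha}{2}.
\end{equation}

\begin{mainthm}\label{B}
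Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain all of whose boundary points are admissible, and let $q_0\in\Omega$. There are $c,C>0$ such that, for $q$ near $\partial\Omega$,
\[
k_\Omega(q_0,q)\ge c\log\log\log\frac1{\dist(q,\partial\Omega)}-C .
\]
In particular, $\Omega$ is Kobayashi complete.
\end{mainthm}

Condition \eqref{angle} is automatic when $\alpha=1$, which gives Theorem~\ref{A}. It is also automatic when $A=0$. A balanced domain with Minkowski function $h$ is locally $\{\re w>\log h(z,1)\}$ in the coordinates $z=z_1/z_2$, $w=-\log z_2$, or in the symmetric ones. So the example of \cite{E1} cannot be made H\"older:

\begin{maincor}\label{Cor}
A bounded pseudoconvex balanced domain in $\C^2$ whose Minkowski function is locally H\"older continuous, with any positive exponent, is Kobayashi complete.
\end{maincor}

Finally, ``Lipschitz'' cannot be replaced by ``H\"older'' in Theorem~\ref{A}, and the threshold in \eqref{angle} is the correct one.

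\begin{mainthm}\label{Dthm}
Let $0<\alpha<1$ and $\arctan A>\pi\alpha/2$. There is a bounded pseudoconvex domain $\Omega\subset\C^2$ with $C^{0,\alpha}$ boundary and a $k_\Omega$-Cauchy sequence converging to a point $p\in\partial\Omega$. Near $p$, the domain has the form \eqref{local} with the given $\alpha$ and $A$.
\end{mainthm}

We do not treat equality in \eqref{angle}, and we do not claim that the rate in Theorem~\ref{B} is optimal.

\subsection*{The method}
We measure the closeness of $q$ to the boundary by $E(q)=\inf H/r^\theta$. The infimum runs over holomorphic graphs $w=\phi(z)$ of radius $r$ in the domain that come within $H$ of $q$ and of the boundary. We show that if $E(q)=e^{-L}$, then $E\le L^8E(q)$ on the Kobayashi ball of radius $c/L$ about $q$. This integrates to Theorem~\ref{B}.

A nearly optimal graph serves as a barrier. The difficulty is to control analytic discs that move fast in the $z$-direction and are far from being graphs. A Hartogs-type extension lemma (Section~\ref{sH}) shows that the $z$-component of such a disc has few critical points, since otherwise there would be a better graph. This leads to a dichotomy (Section~\ref{sK}). Either the disc behaves like a polynomial of bounded degree on a large scale, or the maximal radius of graphs is essentially constant over a long range of heights. In both cases we obtain a barrier (Section~\ref{sM}).

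Dimension two enters through the following theorem of S\l odkowski, which extends work of Forstneri\v c \cite{Fo}. The other tools we use are classical.

\medskip\noindent\textbf{S\l odkowski's theorem} \cite{Sl}. \emph{Let $X\subset\partial\D\times\C$ be a compact set whose fiber over each point of $\partial\D$ is a simply connected continuum. Then the part of the polynomial hull $\widehat X$ lying over $\D$ is a union of graphs of bounded holomorphic functions on $\D$.}
\medskip

We need it only when the fibers are closed Jordan domains that vary continuously.

\subsection*{Notation}
We write $D(a,t)$ for the open disc with center $a$ and radius $t$, and put $D_t=D(0,t)$, $\D=D_1$. Points of $\C^2$ are written $q=(z_q,w_q)$. The Kobayashi--Royden metric is denoted by $\kappa$; its integrated form is $k$ \cite{Ro}. The letters $c,C$ denote positive constants that may change from line to line.

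\section{A model domain and basic estimates}

Fix an admissible boundary point, with constants $\alpha$ and $A_0$ in \eqref{local}. Choose $A>A_0$ still satisfying \eqref{angle}. Take $a_0>0$ small, and then $A_1$ so large that $C|z|^\alpha\le a_0+A_1|z|/2$. Replace $G$ by
\[
\max\{G(z,y),\ A|y|+A_1|z|-a_0\}.
\]
The first entry is the larger one near $0$. The second is the larger one outside the arbitrarily small set $\{(A-A_0)|y|+A_1|z|/2\le2a_0\}$, and we use it to extend the new $G$ to $\C\times\mathbb R$. Put
\[
\delta(z,w)=\re w-G(z,\im w),\qquad M=\{\delta>0\}\subset\C^2 .
\]
Then $M$ agrees with $\Omega$ near $0$. It is pseudoconvex, since near each boundary point it is either convex or the intersection of $\Omega$ with a convex set. We have
\begin{gather}
|\delta(z,w+u)-\delta(z,w)-\re u|\le A|\im u|,\label{cone}\\
|\delta(q)-\delta(q')|\le C|q-q'|^\alpha\quad\text{if }|q-q'|\le1,\label{hold}\\
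M\subset\{\re w+a_0>A|\im w|+A_1|z|\}.\label{bdd}
\end{gather}
By \eqref{angle} we can fix $\nu$, $\theta\in(0,\alpha)$ and $\eps\in(0,1/10)$ such that
\begin{equation}\label{param}
1+\tfrac2\pi\arctan A<\nu,\qquad \nu+2\eps\le1+\theta(1-2\eps).
\end{equation}
In particular $1<\nu<2$. In Sections 2--5, constants may depend on $M,\nu,\theta,\eps$.

A \emph{disc} is a holomorphic map $f=(g,\omega):\D\to M$. By \eqref{bdd} and Harnack's inequality for $\re\omega+a_0$, a bound for $|f(0)|$ gives bounds for $f$ and $f'$ on $D_{0.99}$.

For a holomorphic function $\phi$ put $\delta_\phi(z)=\delta(z,\phi(z))$. A \emph{graph} over $D(z_0,r)$ is a holomorphic function $\phi$ on $D(z_0,r)$ with $\delta_\phi>0$. We also regard it as the disc $\zeta\mapsto(z_0+r\zeta,\phi(z_0+r\zeta))$. For $q\in M$ and $T\ge0$ put
\[
R(q,T)=\sup\{r:\text{ some graph $\phi$ over $D(z_q,r)$ has }|\phi(z_q)-w_q|\le T\}.
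\]
By \eqref{bdd} and the mean value property,
\begin{equation}\label{Rbdd}
R(q,T)\le C(1+|q|+T).
\end{equation}

We use two elementary facts repeatedly. First, by \eqref{cone},
\begin{equation}\label{ray}
\delta(z,w)\ge-h,\quad\delta(z,w')\le h'\quad\Longrightarrow\quad w-w'\notin(-\infty,-h-h').
\end{equation}
Second, if $F$ is holomorphic on $\D$ and omits $(-\infty,-T)$, where $T\ge0$, then
\begin{equation}\label{koebe}
|F(\zeta)-F(0)|\le\frac{4(|F(0)|+T)\,|\zeta|}{(1-|\zeta|)^2}.
\end{equation}
This is the Schwarz lemma for $\sqrt{F+T}$, which has nonnegative real part.

\begin{lemma}\label{minp}
If $f$ is a holomorphic map from a neighborhood of $\overline\D$ to $\C^2$, then $\delta\circ f$ attains its minimum over $\overline\D$ on $\partial\D$.
\end{lemma}

\begin{proof}
Let $m=\min_{\partial\D}\delta\circ f$. The map $f+(0,t)$ sends $\partial\D$ into $M$ for all $t>-m$, and sends $\overline\D$ into $M$ for large $t$. By the continuity principle it sends $\overline\D$ into $M$ for all $t>-m$.
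\end{proof}

The next lemma gives an explicit local Diederich--Forn\ae ss exponent. A positive exponent for Lipschitz domains is due to Harrington \cite{Ha}, and an estimate with exponent $1/2$ for continuous graphs appears in \cite{WY}. For us it is essential that $1/\nu>1/2$.

\begin{lemma}\label{DF}
There is a plurisuperharmonic function $\Psi$ on $M$ with $c\,\delta^{1/\nu}\le\Psi\le\delta^{1/\nu}$.
\end{lemma}

\begin{proof}
For $q\in M$ let $K_q=\{u\in\C:(z_q,w_q-u)\notin M\}$. Then $\delta(q)\in K_q$. By \eqref{cone}, every $u\in K_q$ satisfies $\re u+A|\im u|\ge\delta(q)$. Hence $|u|\ge c\delta(q)$ and $|\arg u|\le\pi/2+\arctan A<\nu\pi/2$. So
\[
\Psi(q)=\min_{u\in K_q}\re u^{1/\nu}
\]
is lower semicontinuous and satisfies the stated bounds.

The set $X=\{(q,u^{1/\nu}):q\in M,\ u\in K_q\}$ is closed in $M\times\C$ and lies in $M\times\{\re t>0\}$. There its complement is the preimage of $M$ under the holomorphic map $(z,w,t)\mapsto(z,w-t^\nu)$. Thus $Y=(M\times\C)\setminus X$ is locally pseudoconvex in $M\times\C$, and hence pseudoconvex. The open set
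\[
\{(q,t)\in M\times\C:\re t<\Psi(q)\}=\bigcap_{\re s\ge0}\bigl(Y+(0,s)\bigr)
\]
is therefore pseudoconvex. By Hartogs' criterion, $-\Psi$ is plurisubharmonic.
\end{proof}

\begin{lemma}\label{wells}
Let $f$ be a disc with $\inf_{D_{1/2}}\delta\circ f\le h$.

\textup{(a)} If $\Gamma\subset\overline D_{0.9}$ is a path of diameter at least $s\in(0,1/2]$, then $\min_\Gamma\delta\circ f\le Ch\log^\nu(1/s)$.

\textup{(b)} If $h\le1/2$, then $\delta\circ f\le Ch\log^\nu(1/h)$ on $\overline D_{0.9}$. Here $C$ also depends on a bound for $|f(0)|$.
\end{lemma}

\begin{proof}
(a) Take a probability measure on $\Gamma$ whose orthogonal projection to some line is normalized length on a segment of length $s$. Its Green potential $U$ in $\D$ is continuous, harmonic off $\Gamma$, at most $C\log(1/s)$ everywhere, and at least $c$ on $D_{1/2}$. The minimum principle gives
\[
\Psi\circ f\ge\frac{\min_\Gamma\Psi\circ f}{C\log(1/s)}\,U .
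\]
Take the infimum over $D_{1/2}$ and use Lemma~\ref{DF}.

(b) Apply (a) to a segment of length $h^{1/\alpha}$ containing the given point. By \eqref{hold}, $\delta\circ f$ varies by at most $Ch$ on this segment.
\end{proof}

\begin{lemma}\label{escape}
Let $(g,\omega)$ map a plane domain $U$ holomorphically into $M$. Let $\phi$ be holomorphic near $g(U)$, and put $F=\omega-\phi\circ g$. If $F(\zeta_1)=-S<0$, then the component of $\{\delta_\phi\circ g>S/2\}$ containing $\zeta_1$ is not relatively compact in $U$.
\end{lemma}

\begin{proof}
By \eqref{cone}, $\delta_\phi\circ g>v:=-\re F-A|\im F|$, and $v(\zeta_1)=S$. If the component were relatively compact, then $v\le S/2$ on its boundary. So $v$ would be nonconstant and have a local maximum. This contradicts the open mapping theorem for $F$.
\end{proof}

\begin{lemma}\label{island}
Let $f=(g,\omega)$ be a disc. Suppose that the component $W$ of $\{|g-g(\zeta_0)|<r\}$ containing $\zeta_0$ is relatively compact in $\D$. Then there is a graph over $D(g(\zeta_0),r)$ passing through $f(\zeta_0)$.
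\end{lemma}

\begin{proof}
For large $T$, the set $f(\partial W)$ lies in
\[
X=\{|z-g(\zeta_0)|=r,\ |\im w|\le T,\ 1/T\le\delta(z,w)\le T\},
\]
whose fibers are closed Jordan domains. Hence $f(\zeta_0)\in\widehat X$. By S\l odkowski's theorem, $f(\zeta_0)$ lies on the graph of a holomorphic function $\phi$ on $D(g(\zeta_0),r)$, and this graph is contained in $\widehat X$. The fibers of $X$ are polynomially convex, so $\widehat X$ and $X$ agree over the circle. Thus $\delta_\phi>0$ near the circle. By Lemma~\ref{minp}, $\delta_\phi>0$ everywhere.
\end{proof}

Call $g$ \emph{$d$-regular} on a round disc $D$ if $g'=Pe^s$ on $D$, where $P\not\equiv0$ is a polynomial of degree at most $d$ and $s$ is holomorphic with $|s|\le1$. This property passes to smaller discs.

\begin{lemma}\label{regular}
Let $f=(g,\omega)$ be a disc with $g$ $d$-regular on $D_t$, and put $\mu=\sup_{D_t}|g-g(0)|$. Then:

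\textup{(a)} $t\sup_{D_t}|P|\le C_d\,\mu$;

\textup{(b)} $\operatorname{diam}g(\Gamma)\ge c_d\,\mu$ for every path $\Gamma\subset\overline D_{0.9t}$ of diameter at least $t/4$;

\textup{(c)} $R(f(0),0)\ge c_d\,\mu/3$.
\end{lemma}

\begin{proof}
For (a) and (b), normalize $t=1$, $g(0)=0$ and $\sup_\D|P|=1$. Then $\mu\le e$. The normalized functions $g$ form a compact family of nonconstant functions, for locally uniform convergence. The continua in $\overline D_{0.9}$ of diameter at least $1/4$ form a compact family in the Hausdorff metric. This gives (a) and (b).

By (b), the component of $\{|g-g(0)|<c_d\mu/3\}$ containing $0$ lies in $D_{t/2}$. So (c) follows from Lemma~\ref{island}.
\end{proof}

\section{A Hartogs lemma for graphs}\label{sH}

We first fill in an almost holomorphic annulus that lies close to $\partial M$.

\begin{lemma}\label{fill}
There is $b\in(0,1/8)$, depending only on $A$, with the following property. Let $\gamma$ be holomorphic near $\overline\D$. Let $\Phi$ be smooth near $\{b\le|\zeta|\le1\}$, with $|\partial\Phi/\partial\bar\zeta|\le h$ and $|\delta(\gamma,\Phi)|\le h$ on this annulus. Then
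\[
\delta\Bigl(\gamma(0),\frac1{2\pi}\int_0^{2\pi}\Phi(e^{ix})\,dx\Bigr)\ge-Ch .
\]
\end{lemma}

\begin{proof}
The constants in this proof depend only on $A$. The Cauchy--Pompeiu formula gives $\Phi=\Phi_++\Phi_-+\Phi_0$ on $b<|\zeta|<1$. Here $|\Phi_0|\le2h$, the function $\Phi_+$ is holomorphic on $\D$, and $\Phi_-$ is holomorphic on $|\zeta|>b$ and vanishes at $\infty$. The mean in the statement is $\Phi_+(0)$.

Put $m=\max_{|\zeta|=1/2}|\Phi_-|$. By \eqref{cone} we have
\begin{equation}\label{fill1}
\delta(\gamma,\Phi_+)\ge-C(m+h)
\end{equation}
on $|\zeta|=1/2$, and hence on $\overline D_{1/2}$ by Lemma~\ref{minp}. Also $\delta(\gamma,\Phi_++\Phi_-)\le Ch$ on the annulus. By \eqref{ray}, $-\Phi_-$ omits $(-\infty,-C_0(m+h))$ on $b<|\zeta|\le1/2$, for some $C_0\ge1$. The same holds on $|\zeta|\ge1/2$, where $|\Phi_-|\le m$.

Apply \eqref{koebe} to $\xi\mapsto-\Phi_-(b/\xi)$ at $|\xi|=2b$. This gives $m\le32C_0b(m+h)$. With $b=1/(64C_0)$ we get $m\le h$. Now evaluate \eqref{fill1} at $0$.
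\end{proof}

Say that a holomorphic function $\phi$ on $D(z_q,r)$ is \emph{$h$-flat at $q$, of radius $r$}, if $|\phi(z_q)-w_q|\le h$ and $|\delta_\phi|\le h$ on $D(z_q,r)$.

In the rest of this section and in Section~\ref{sK} we fix $N\ge1$. Constants may depend on $N$, and $L$ is sufficiently large in terms of $N$. We put $\ell=L^{-4}$ and consider a disc $f=(g,\omega)$ and a number $h$ with
\begin{equation}\label{standing}
|f(0)|\le N,\qquad\delta(f(0))\le h,\qquad e^{-NL}\le h\le e^{-L/2}.
\end{equation}

\begin{lemma}\label{hartogs}
Let $L^{-2}\le t\le1/8$ and let $V$ be holomorphic on $D_{2t}$. Suppose that each $\zeta$ with $bt\le|\zeta|\le t$ satisfies one of the following:

\textup{(i)} $|V|\le\ell|g'|$ on $D(\zeta,\ell)$;

\textup{(ii)} there is an $hL^5$-flat function at $f(\zeta)$ of radius at least
\[
4\sup_{D(\zeta,\ell)}\bigl(|g-g(\zeta)|+|V|\bigr).
\]
Then $|V(0)|\le R(f(0),hL^{10})$.
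\end{lemma}

\begin{proof}
\emph{Step 1: \textup{(i)} implies \textup{(ii)}.}
Put $\mu=\sup_{D(\zeta,2\ell)}|g-g(\zeta)|$. By Cauchy's estimate, (i) gives $|V|\le\mu$ on $D(\zeta,\ell)$. So it suffices to find an $hL^5$-flat function of radius at least $8\mu$. By Lemma~\ref{wells}(b), $\delta(f(\zeta))\le ChL^2$. If $\mu\le h^{1/\alpha}$, the constant $\omega(\zeta)$ works, by \eqref{hold}.

Suppose that $\mu>h^{1/\alpha}$. The subharmonic function $v=\log^+(|g-g(\zeta)|/(16\mu))$ is at most $CL$ on $D(\zeta,1/2)$. If $v$ vanished on a path from $\zeta$ to $\partial D(\zeta,1/2)$, Beurling's projection theorem would give $v(\zeta')\le CL|\zeta'-\zeta|^{1/2}$. Then $v\le CL^{-1/2}$ on $D(\zeta,L^{-3})$. This is impossible, because the Schwarz lemma gives $\sup_{D(\zeta,L^{-3})}|g-g(\zeta)|\ge L\mu/2$.

So Lemma~\ref{island} gives a graph through $f(\zeta)$ of radius $16\mu$. By Lemma~\ref{wells}(b), $\delta\le ChL^4$ on its restriction to radius $8\mu$. This proves (ii).

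\emph{Step 2: gluing.}
Put $h'=hL^5$. Choose points $\zeta_j$ in the annulus $bt\le|\zeta|\le t$ and smooth functions $\chi_j\ge0$ supported in $D(\zeta_j,\ell/2)$, with $\sum\chi_j=1$ near the annulus and $\sum|\nabla\chi_j|\le C/\ell$. Let $\phi_j$ be the flat function at $f(\zeta_j)$ given by (ii). Put
\[
\Phi_j(\zeta,\lambda)=\phi_j\bigl(g(\zeta)+\lambda V(\zeta)\bigr),\qquad\zeta\in D(\zeta_j,\ell),\quad|\lambda|<2 .
\]
By \eqref{ray} and \eqref{koebe}, $|\omega-\Phi_j(\cdot,0)|\le Ch'$ on $D(\zeta_j,\ell/2)$.

Fix $\zeta\in D(\zeta_j,\ell/2)\cap D(\zeta_k,\ell/2)$. The function $\lambda\mapsto\Phi_j(\zeta,\lambda)-\Phi_k(\zeta,\lambda)$ omits $(-\infty,-2h')$ and has modulus at most $Ch'$ at $0$. Hence its modulus is at most $Ch'$ for $|\lambda|\le1$. Therefore $\Phi=\sum\chi_j\Phi_j$ satisfies
\[
|\delta(g+\lambda V,\Phi)|\le Ch',\qquad|\partial\Phi/\partial\bar\zeta|\le Ch'/\ell=ChL^9
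\]
on the annulus, for $|\lambda|\le1$.

The function $\psi(\lambda)=\frac1{2\pi}\int_0^{2\pi}\Phi(te^{ix},\lambda)\,dx$ is holomorphic on $\D$, and $|\psi(0)-\omega(0)|\le Ch'$. Apply Lemma~\ref{fill} in the variable $\zeta/t$, for each fixed $\lambda$. It gives
\[
\delta\bigl(g(0)+\lambda V(0),\psi(\lambda)\bigr)\ge-ChL^9 .
\]
If $V(0)\ne0$, then $z\mapsto\psi\bigl((z-g(0))/V(0)\bigr)+hL^{10}/2$ is the required graph.
\end{proof}

\section{A dichotomy for discs}\label{sK}

We need two facts about polynomials.

\begin{lemma}\label{tract}
Let $p$ be a polynomial of degree at most $n$ with $p(0)=0$ and $1/2\le\sup_\D|p|\le2$. There are points $\xi_j\to\infty$ with $\xi_0=0$, and radii $t_j\ge|\xi_{j+1}-\xi_j|$, with the following properties. If $x_j=1-\re p(\xi_j)$ and $u_j=|\xi_j|+4t_j$, then
\[
x_{j+1}\ge(1+c)x_j,\qquad\tfrac18\le u_j\le Cx_j,\qquad t_j\ge cu_j,
\]
and $\re p\le1-x_j/2$ on $D(\xi_j,4t_j)$. The constants depend only on $n$.
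\end{lemma}

\begin{proof}
Given $\xi_j$, define $t_j$ by $\sup_{D(\xi_j,4t_j)}|p-p(\xi_j)|=x_j/2$. This gives the bound on $\re p$. Let $\xi_{j+1}$ minimize $\re p$ on $\overline D(\xi_j,t_j)$. By compactness, $\sup_\D(-\re Q)\ge c\sup_{D_4}|Q|$ for polynomials $Q$ of degree at most $n$ with $Q(0)=0$. Hence $x_{j+1}\ge(1+c)x_j$. Since $x_0=1$, it follows that $\xi_j\to\infty$.

We have $|p|\le\sum_{i\le j}x_i/2\le Cx_j$ on the polygon $\xi_0\xi_1\dots\xi_j$ and on $\overline D(\xi_j,4t_j)$. The union of these sets contains points of every modulus in $[0,u_j]$. Lagrange interpolation at points of moduli $ku_j/n$, $0\le k\le n$, gives the upper bound in
\[
x_j/4\le\sup_{D_{u_j}}|p|\le Cx_j .
\]
The lower bound follows from the definition of $t_j$. By the Schwarz lemma, this supremum is at most $2u_j$ if $u_j\le1$, and at least $u_j/2$ if $u_j\ge1$. Thus $1/8\le u_j\le Cx_j$. Finally, Bernstein's inequality gives $|p'|\le Cx_j/u_j$ on $D_{u_j}$, so $x_j/2\le Ct_jx_j/u_j$.
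\end{proof}

\begin{lemma}\label{runge}
For each $\beta>0$ there is $C_\beta$ with the following property. For every continuum $\Gamma\subset\overline D_2$ joining $0$ to $\partial D_2$, there is a polynomial $v$ with $v(0)=1$, $|v|\le C_\beta$ on $D_2$, and $\re v\le0$ on $\{\xi\in D_2:\dist(\xi,\Gamma)\ge\beta/2\}$.
\end{lemma}

\begin{proof}
Choose a finite $\beta/4$-net $\{\Gamma_i\}$ among these continua, for the Hausdorff metric. The origin lies in the unbounded component of the complement of $K_i=\{\xi\in\overline D_2:\dist(\xi,\Gamma_i)\ge\beta/4\}$. By Runge's theorem there is a polynomial $v_i$ with $v_i(0)=1$ and $|v_i+1|\le1$ on $K_i$. One of these finitely many polynomials works for $\Gamma$.
\end{proof}

\begin{proposition}\label{key}
Assume \eqref{standing}, and assume that
\begin{equation}\label{nearmax}
|g'(0)|\ge e^{-NL},\qquad R(f(0),hL^{10})\le L^N|g'(0)| .
\end{equation}
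Put $d=\lceil2(N+4)/\eps\rceil$. There is $\tau\in[c/L,L^{-2\eps}]$ such that:

\textup{(a)} $g$ is $d$-regular on $D_\tau$;

\textup{(b)} if $\tau<L^{-2\eps}$, then $R(f(0),h)\le CR(f(0),0)$.
\end{proposition}

\begin{proof}
(a) Put $a=b/16$. Let $\zeta_i$ be the zeros of $g'$ in $D_a$, counted with multiplicity, and let
\[
B(\zeta)=\prod_i\frac{a(\zeta-\zeta_i)}{a^2-\bar\zeta_i\zeta}.
\]
Since $|B|\ge1$ outside $D_a$, the holomorphic function $V=\ell g'/B$ satisfies condition (i) of Lemma~\ref{hartogs} with $t=1/8$. By that lemma and \eqref{nearmax},
\[
\sum_i\log\frac a{|\zeta_i|}\le(N+4)\log L .
\]
So $g'$ has at most $C\log L$ zeros in $D_{a/2}$, and at most $d$ zeros in $D_{2L^{-\eps}}$. On the latter disc write $g'=Pe^s$, where the polynomial $P$ has exactly these zeros and $s(0)=0$.

Let $B_1$ be the Blaschke product for $D_{a/2}$ formed with the zeros of $g'$ in $D_{a/2}$. On that disc $g'/B_1$ has no zeros and is bounded by $C$. Its modulus at $0$ is at least $e^{-NL}$. By Harnack's inequality, its logarithmic derivative is bounded by $CL$ on $D_{a/4}$. On $D_{L^{-\eps}}$ we also have $|B_1'/B_1-P'/P|\le CL^\eps\log L$. Hence
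\begin{equation}\label{sprime}
|s'|\le CL\quad\text{on }D_{L^{-\eps}} .
\end{equation}
Let $\tau$ be the largest number in $(0,L^{-2\eps}]$ with $|s|\le1$ on $D_\tau$. Then $\tau\ge c/L$ and (a) holds.

(b) Suppose that $\tau<L^{-2\eps}$, so that $\sup_{D_\tau}|s|=1$. Put $\mu=\sup_{D_\tau}|g-g(0)|$. By Lemma~\ref{regular}(c), it suffices to prove $R(f(0),h)\le C\mu$. We find a region on which $g'$ is very small, and show that a larger graph would allow us to increase $V$ there.

\emph{The region.} Put $\tilde g(\xi)=g(\tau\xi)$. By \eqref{sprime}, $|s(\tau\xi)|\le CL$ for $|\xi|<L^\eps$. Let $p$ be the Taylor polynomial of $s(\tau\xi)$ of degree $n=\lceil4/\eps\rceil$. It approximates $s(\tau\xi)$ within $C/L$ for $|\xi|\le L^{\eps/2}$. So Lemma~\ref{tract} applies to $p$. By Lemma~\ref{regular}(a),
\[
|\tilde g'(\xi)|\le C\mu(1+|\xi|)^de^{\re p(\xi)}\qquad(|\xi|\le L^{\eps/2}).
\]
Put $Y=\log^2L$, and let $J$ be the first index with $|\xi_J|\ge2Y$. For $j<J$ we have $u_j\le Cx_j\le CY^n\le L^{\eps/2}$. Hence $J\le C\log Y$, and
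\begin{equation}\label{decay}
|\tilde g'|\le C\mu\,x_j^de^{-x_j/2}\quad\text{on }D(\xi_j,4t_j),\qquad j<J .
\end{equation}
Since $t_j\le Cx_j$ and the $x_j$ grow geometrically, summing along the chain gives a constant $C_1\ge1$ with
\begin{equation}\label{trapped}
|\tilde g-g(0)|\le C_1\mu\quad\text{on }\bigcup_{j<J}D(\xi_j,4t_j).
\end{equation}

Assume, for a contradiction, that there is a graph $\psi$ over $D(g(0),100C_1\mu)$ with $|\psi(g(0))-\omega(0)|\le h$. By Lemma~\ref{wells}(b), $\delta_\psi\le ChL^2$ on $D(g(0),90C_1\mu)$. So $F(\xi)=\omega(\tau\xi)-\psi(\tilde g(\xi))$ omits $(-\infty,-ChL^2)$ on the set in \eqref{trapped}. Applying \eqref{koebe} successively on the discs of the chain gives
\[
|F|\le C^JhL^2\le hL^3\quad\text{on }\bigcup_{j<J}D(\xi_j,2t_j),
\]
because $C^J$ is bounded by a power of $\log L$. Thus
\begin{equation}\label{flat}
\psi\text{ is $hL^5$-flat at $f(\tau\xi)$, of radius $80C_1\mu$, if }\xi\in\bigcup_{j<J}D(\xi_j,2t_j).
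\end{equation}

\emph{The contradiction.} Follow the polygon $\xi_0\xi_1\dots\xi_J$ until it first meets $|\xi|=2Y$, and let $\Gamma$ be this path scaled by $1/Y$. Let $\beta\in(0,b/2)$ be a small constant, and take $v$ from Lemma~\ref{runge}. With another small constant $c_1>0$, put
\[
t=\tau Y,\qquad V(\zeta)=\ell g'(\zeta)\exp\bigl(c_1Yv(\zeta/t)\bigr).
\]
We check the hypothesis of Lemma~\ref{hartogs} at a point $\zeta=\tau\xi$ with $bY\le|\xi|\le Y$.

If $\dist(\xi/Y,\Gamma)\ge\beta$, then (i) holds, since $\ell/t\le\beta/2$.

Otherwise $\xi$ lies within $\beta Y$ of a segment $[\xi_j,\xi_{j+1}]$ with $j<J$. Then $u_j\ge bY/2$. So $t_j\ge c_2Y$ and $x_j\ge c_2Y$, where $c_2$ does not depend on $\beta$ or $c_1$. Choose $\beta\le c_2$, and then $c_1=c_2/(4C_\beta)$. We get $\xi\in D(\xi_j,2t_j)$ and $D(\xi,\ell/\tau)\subset D(\xi_j,4t_j)$. By \eqref{decay},
\[
|V|\le C\mu\,x_j^de^{-x_j/4}\le\mu\quad\text{on }D(\zeta,\ell)
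\]
for large $L$. Together with \eqref{trapped} and \eqref{flat}, this gives (ii).

Lemma~\ref{hartogs} and \eqref{nearmax} now give $\exp(c_1\log^2L)\le L^{N+4}$, which is false for large $L$. Hence $R(f(0),h)\le100C_1\mu$.
\end{proof}

\section{Proof of Theorem~\ref{B}}\label{sM}

An \emph{$(r,H)$-graph at} $q\in M$ is a graph $\phi$ over $D(z_q,r)$ such that
\[
|\phi(z_q)-w_q|\le H,\qquad\inf_{D(z_q,r/2)}\delta_\phi\le H .
\]
Define
\[
E(q)=\inf\{H/r^\theta:\text{ there is an $(r,H)$-graph at }q\}.
\]
Let $|q|\le1$. For every $(r,H)$-graph at $q$, \eqref{Rbdd} and Lemma~\ref{wells}(b) give
\begin{equation}\label{apriori}
H/r^\theta\ge c\min\{H,1\},\qquad\delta(q)\le CH^{1/2}.
\end{equation}
The constant $w_q$ is a $(c\delta(q)^{1/\alpha},\delta(q))$-graph at $q$. Hence
\begin{equation}\label{Edelta}
c\,\delta(q)^2\le E(q)\le C\delta(q)^{1-\theta/\alpha}\qquad(q\in M,\ |q|\le1).
\end{equation}

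For an $(r,H)$-graph $\phi$ at $q$ and $T\ge H$, define the boxes
\begin{align*}
Q(\phi,T)&=\{(z,w)\in M:|z-z_q|<r/8,\ |w-\phi(z)|<2T\},\\
Q^*(\phi,T)&=\{(z,w)\in M:|z-z_q|\le r/4,\ |w-\phi(z)|\le T\}.
\end{align*}
Note that $q\in Q(\phi,T)\subset Q^*(\phi,2T)$.

\begin{lemma}\label{recenter}
Let $\phi$ be an $(r,H)$-graph at $q$, let $T\ge H$, and let $q'\in Q^*(\phi,T)$.

\textup{(a)} $E(q')\le CT/r^\theta$.

\textup{(b)} Let $\psi$ be a graph over $D(z_{q'},\rho)$, where $\rho\ge2r$, with $|\psi(z_{q'})-w_{q'}|\le T$. Then $|\psi-\phi|\le CT$ on $D(z_q,r/2)$, and $\psi$ restricts to a $(\rho/2,CT)$-graph at $q$.
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{wells}(a), $\inf_{D(z_{q'},r/4)}\delta_\phi\le CH$. So $\phi$ restricts to an $(r/2,CT)$-graph at $q'$.

(b) The function $F=\psi-\phi$ is defined on $D(z_q,r)$. Suppose that $F=-S<0$ at a point of $D(z_q,3r/4)$. Lemma~\ref{escape} gives a path from this point to $\partial D(z_q,0.9r)$ on which $\delta_\phi>S/2$. By Lemma~\ref{wells}(a), $S\le CH$. Thus $F$ omits $(-\infty,-CH)$ on $D(z_q,3r/4)$. Also $|F(z_{q'})|\le2T$. Applying \eqref{koebe} after a M\"obius transformation gives $|F|\le CT$ on $D(z_q,r/2)$. The last assertion follows from this and \eqref{cone}.
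\end{proof}

\begin{proposition}\label{main}
There are $c,L_0>0$ with the following property. If $q\in M$, $|q|\le1$ and $E(q)=e^{-L}$ with $L\ge L_0$, then $E\le L^8E(q)$ on the set $\{k_M(q,\cdot)\le c/L\}$.
\end{proposition}

\begin{proof}
Choose an $(r,H)$-graph $\phi$ at $q$ with $H/r^\theta\le2E(q)$. By \eqref{apriori} and \eqref{Edelta},
\[
e^{-CL}\le H\le Ce^{-L},\qquad r\ge e^{-CL}.
\]
By the choice of $\phi$,
\begin{equation}\label{minimal}
\text{every $(r',H')$-graph at $q$ satisfies }r'\le r(2H'/H)^{1/\theta}.
\end{equation}

We shall find an $(r_1,H_1)$-graph $\phi_1$ at $q$ and a number $T$ with
\begin{equation}\label{range}
r_1\ge r,\qquad H\le H_1\le HL^5,\qquad H_1\le T\le HL^7,
\end{equation}
such that every disc $f=(g,\omega)$ with $f(0)\in Q(\phi_1,T)$ satisfies
\begin{equation}\label{goal}
|g'(0)|\le CLr_1,\qquad|F'(0)|\le CLT,\qquad\text{where }F=\omega-\phi_1\circ g .
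\end{equation}
This suffices. To leave $Q(\phi_1,T)$, a curve in $M$ starting at $q$ must change $z$ by $r_1/8$ or change $w-\phi_1(z)$ by $T$. By \eqref{goal}, this requires $\kappa_M$-length at least $c/L$. On $Q(\phi_1,T)$, Lemma~\ref{recenter}(a) gives $E\le CT/r_1^\theta\le L^8E(q)$.

\emph{Estimates for any box satisfying \eqref{range}.}
By \eqref{bdd} and \eqref{Rbdd}, all the boxes below lie in a bounded set depending only on $M$. Let $f(0)\in Q(\phi_1,T)$. Let $\sigma$ be the largest number in $(0,1/2]$ such that $|g-g(0)|\le r_1/8$ on $D_\sigma$. By Lemma~\ref{wells}(b), $\delta_{\phi_1}\le CH_1L^\nu$ on $D(z_q,0.9r_1)$. So $F$ omits $(-\infty,-CH_1L^\nu)$ on $D_\sigma$. Cauchy's estimate and \eqref{koebe} give
\begin{equation}\label{crude}
|g'(0)|\le r_1/\sigma,\qquad|F'(0)|\le C(T+H_1L^\nu)/\sigma .
\end{equation}

Suppose that $\sigma\le1/4$, and put $m(t)=\sup_{D_t}|g-g(0)|$. Then $m(\sigma)=r_1/8\ge e^{-CL}$ and $m(2\sigma)\le C$. The three circles theorem gives $m((1-1/L)\sigma)\ge cr_1$. So there is $\zeta_*$ with $|\zeta_*|\le(1-1/L)\sigma$ and $|g'(\zeta_*)|\ge cr_1/\sigma$. Define the disc $f_*=(g_*,\omega_*)$ by $f_*(\zeta)=f(\zeta_*+\zeta/2)$. Using \eqref{koebe} for $F$ on $D_\sigma$, we get
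\begin{equation}\label{star}
|g_*'(0)|\ge cr_1/\sigma,\qquad f_*(0)\in Q^*\bigl(\phi_1,CL^2(T+H_1L^\nu)\bigr)\subset Q^*(\phi_1,HL^{10}).
\end{equation}
Put $h=HL^{12}$. Then $\delta(f_*(0))\le h\le e^{-L/2}$. By Lemma~\ref{recenter}(b) and \eqref{minimal},
\[
R(f_*(0),hL^{10})\le\max\{2r_1,\ CrL^{22/\theta}\}\le CL^{22/\theta}|g_*'(0)| .
\]
So Proposition~\ref{key} applies to $f_*$ and $h$, with $N$ independent of $q$, $L$ and $f$. Let $\tau(f_*)$ be the radius it provides. By part (a) of that proposition and Lemma~\ref{regular}(c),
\begin{equation}\label{lower}
R(f_*(0),0)\ge c\,\tau(f_*)\,|g_*'(0)|\ge\frac{cr_1}{\sigma L}.
\end{equation}

Now put $\Lambda=L^{\theta(1-2\eps)}$. We first apply this construction to the box $Q(\phi,\Lambda H)$, with $(r_1,H_1)=(r,H)$. There are two cases.

\emph{Case 1: every disc centered in $Q(\phi,\Lambda H)$ with $\sigma\le1/4$ has $\tau(f_*)=L^{-2\eps}$.}
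We prove \eqref{goal} for $\phi_1=\phi$ and $T=\Lambda H$. Put $t_0=L^{-2\eps}/4$. If $\sigma>t_0$, then \eqref{goal} follows from \eqref{crude}, because $L^{\nu+2\eps}\le L\Lambda$ by \eqref{param}.

Let $\sigma\le t_0$. Then $g$ is $d$-regular on $D(\zeta_*,2t_0)$, and hence on $D_{t_0}$. Lemma~\ref{regular}(c) and the Schwarz lemma give
\[
R(f(0),0)\ge c\,m(t_0)\ge c\,rt_0/\sigma .
\]
On the other hand, Lemma~\ref{recenter}(b) and \eqref{minimal} give
\[
R(f(0),0)\le Cr\Lambda^{1/\theta}=CrL^{1-2\eps}.
\]
Therefore $1/\sigma\le CL$. This proves the first inequality in \eqref{goal}.

For the second, suppose that $F=-S<0$ at a point of $D_{\sigma/2}$. Lemma~\ref{escape} gives a path $\Gamma\subset\overline D_{0.9\sigma}$ from this point to $\partial D_{0.9\sigma}$ with $\delta_\phi>S/2$ on $g(\Gamma)$. Lemma~\ref{regular}(b), applied on $D_\sigma$, gives $\operatorname{diam}g(\Gamma)\ge cr$. By Lemma~\ref{wells}(a), $S\le CH$. So $F$ omits $(-\infty,-CH)$ on $D_{\sigma/2}$, and \eqref{koebe} gives $|F'(0)|\le CT/\sigma\le CLT$.

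\emph{Case 2: some disc centered in $Q(\phi,\Lambda H)$ has $\sigma\le1/4$ and $\tau(f_*)<L^{-2\eps}$.}
Let $q'=f_*(0)$ for this disc, and put $R_0=R(q',0)$. By \eqref{star} and $\nu<2$, we have $q'\in Q^*(\phi,HL^4)$. By Proposition~\ref{key}(b), $R(q',h)\le CR_0$.

If $R_0\le4r$, put $\phi_1=\phi$ and $r_1=r$. Otherwise take a graph through $q'$ over $D(z_{q'},R_0/2)$, put $r_1=R_0/4$, and let $\phi_1$ be the restriction of this graph to $D(z_q,r_1)$. Put $H_1=HL^5$ and $T=HL^7$. By Lemma~\ref{recenter}(b), in both cases $\phi_1$ is an $(r_1,H_1)$-graph at $q$. Moreover \eqref{range} holds, and
\[
q'\in Q^*(\phi_1,H_1),\qquad R(q',h)\le Cr_1 .
\]

We claim that $R(q'',0)\le Cr_1$ for all $q''\in Q^*(\phi_1,HL^{10})$. Let $\psi$ be a graph through $q''$ over $D(z_{q''},\rho)$, with $\rho\ge2r_1$. It is defined on $D(z_{q'},\rho/2)$. By Lemma~\ref{recenter}(b), $|\psi(z_{q'})-w_{q'}|\le CHL^{10}\le h$. So $\rho/2\le R(q',h)\le Cr_1$, which proves the claim.

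Now let $f$ be any disc centered in the new box $Q(\phi_1,T)$, and define $\sigma$ and $f_*$ with respect to this box. If $\sigma\le1/4$, then \eqref{star}, \eqref{lower} and the claim give $1/\sigma\le CL$. This bound is trivial if $\sigma>1/4$. Since $H_1L^\nu\le T$, \eqref{crude} gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $\Theta(q)=\log\log\log(K/\dist(q,\partial\Omega))$, with $K$ so large that $\Theta\ge0$ on $\Omega$.

Fix $p\in\partial\Omega$ and form the model $M$ at $p$. Let $U$ be a small neighborhood of $p$. Since $\Omega$ is bounded, every holomorphic map $\D\to\Omega$ with center in $U$ sends a fixed smaller disc into the neighborhood where $\Omega$ and $M$ agree. Hence $\kappa_M\le C\kappa_\Omega$ on $U\cap\Omega$. Put $L(q)=\log(1/E(q))$. By \eqref{hold} and \eqref{Edelta}, after shrinking $U$, the function $L$ is large on $U\cap\Omega$ and comparable to $\log(1/\dist(\cdot,\partial\Omega))$. So $|\log\log L-\Theta|\le C$ there.

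By Proposition~\ref{main}, along an arc in $U\cap\Omega$ that starts at $q$ and has $\kappa_\Omega$-length at most $c/L(q)$, the function $L$ drops by at most $8\log L(q)$. Hence $\log\log L$ drops by at most $C/L(q)$. Cut a compact curve in $U\cap\Omega$ into successive arcs of length $c/L(q)$, where $q$ is the initial point of each arc; the last arc may be shorter. The process terminates because $L$ is bounded on the curve. Summing, and then reversing the curve, we see that the values of $\Theta$ at its endpoints differ by at most $C(1+\text{length})$.

Cover $\partial\Omega$ by finitely many such sets $U$. Since $\kappa_\Omega(q;X)\ge c|X|$, there is $c_0>0$ such that every curve of $\kappa_\Omega$-length at most $c_0$ lies in one of these sets or in a fixed compact subset of $\Omega$. So $\Theta$ changes by at most $C$ along such a curve. Subdividing an arbitrary curve gives
\[
|\Theta(q)-\Theta(q_0)|\le C\bigl(1+k_\Omega(q_0,q)\bigr).
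\]
This is the stated estimate. It shows that Kobayashi balls are relatively compact in $\Omega$, so $k_\Omega$ is complete.
\end{proof}

\section{Proof of Theorem~\ref{Dthm}}

We use logarithmic wells and a chain of horizontal and vertical discs, as in \cite{E1}. By Theorem~\ref{B}, a boundary that is H\"older and independent of $\im w$ cannot work. The new ingredients are to replace $\re w$ by $\re w^\eta$, and to let the cores of the wells depend on $w$.

Put $\gamma=1/\alpha$. Choose $A'<A$ and $\beta,\lambda,\eta$ with
\[
\alpha<\frac1\beta<\lambda<\frac1\eta-1<\frac2\pi\arctan A' .
\]
Then $1<\beta<\gamma$ and $1/2<\eta<1$. Write $w=x+iy$, and consider the cones
\[
S=\{x\le-A|y|\}\subset S'=\{x\le-A'|y|\}.
\]
The function $\re w^\eta=|w|^\eta\cos(\eta\arg w)$, $|\arg w|\le\pi$, is continuous and subharmonic on $\C$. Indeed, near the negative axis it is the maximum of two harmonic branches, and the origin is removable. By the choice of $\eta$, it is at most $-c|w|^\eta$ on $S'$.

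\subsection*{The potential}
Put $a_j=2^{-\beta j}$ and
\[
U(z,w)=\sum_{j\ge1}2^{-\eta j}\log\frac{\max\{|z-a_j|,\ |w|^\gamma,\ 2^{-\gamma j}\}}{a_j}.
\]
The series converges locally uniformly. So $U$ is continuous and plurisubharmonic. It is bounded below, and $U(0,0)=0$. At $w=0$ the $j$th term is at most $a_j^{\eta/\beta}\log(1+|z|/a_j)$. These bounds sum to at most $C|z|^{\eta/\beta}$, since $0<\eta/\beta<1$. At $(a_j,0)$ the $j$th term equals $-(\gamma-\beta)j2^{-\eta j}\log2$. Hence
\begin{equation}\label{U0}
U(z,0)\le C|z|^{\eta/\beta},\qquad U(a_j,0)\le-cj2^{-\eta j}\quad\text{for large }j .
\end{equation}
On $\{w\ne0\}$ the function $U$ is locally Lipschitz, and almost everywhere
\[
|\nabla_wU|\le\frac{\gamma}{|w|}\sum_{2^{-j}\le|w|}2^{-\eta j}\le C|w|^{\eta-1},\qquad
|\nabla_zU|\le\sum_j\frac{2^{-\eta j}}{\max\{|w|,2^{-j}\}^\gamma}\le C|w|^{\eta-\gamma}.
\]
In particular $|U(z,w)-U(z,0)|\le C|w|^\eta$. Also $|\nabla_zU|\le C$ for $|z|>1$.

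Put $\Pi=\re w^\eta+mU$, with $m>0$ small. We have $\partial_x\re w^\eta\ge\eta\cos((1-\eta)\pi)|w|^{\eta-1}$, and the cosine is positive. So, with constants independent of small $m$,
\begin{gather}
\partial_x\Pi\ge c|w|^{\eta-1},\qquad|\partial_y\Pi|\le C|w|^{\eta-1},\qquad|\nabla_z\Pi|\le C|w|^{\eta-\gamma},\label{grad}\\
\Pi(z,w)\le mU(z,0)+\begin{cases}C|w|^\eta&\text{for all }w,\\-c|w|^\eta&\text{for }w\in S'.\end{cases}\label{Pi}
\end{gather}

\subsection*{The domain}
By \eqref{grad}, $\Pi$ increases strictly from $-\infty$ to $\infty$ in $x$. So $\{\Pi<0\}=\{x<G_0(z,y)\}$ for a continuous function $G_0$. Where $w=G_0+iy\ne0$, this function is locally Lipschitz, with
\[
|\partial_yG_0|\le C,\qquad|\nabla_zG_0|\le C|w|^{1-\gamma}.
\]
By continuity, $G_0$ is uniformly Lipschitz in $y$, and $\operatorname{sgn}(G_0)|G_0|^\gamma$ is uniformly Lipschitz in $z$. Hence $G_0$ is uniformly $\alpha$-H\"older in $z$. It is locally Lipschitz on $\{y\ne0\}$, and also on $\{|z|>1\}$, where $|\nabla_zG_0|\le C|w|^{1-\eta}$.

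For $x\ge0$ we have $\Pi\ge c|w|^\eta-C$, so $G_0$ is bounded above. By \eqref{Pi}, $G_0(z,y)\ge-A'|y|-C$ for $z$ in a bounded set. Define
\[
G_1(z,y)=\min_{y'\in\mathbb R}\bigl(G_0(z,y')+A|y-y'|\bigr).
\]
Since $A'<A$, the minimum is attained, and the minimizers stay bounded when $(z,y)$ does. The function $G_1$ is $A$-Lipschitz in $y$ and $\alpha$-H\"older in $z$. If $|z|\le2$ and $|y|$ is large, every minimizer has $|y'|\ge1$, because $G_0$ is bounded above. So $G_1$ is locally Lipschitz outside a bounded set. The open set
\[
\Omega_1=\{x<G_1(z,y)\}=\{(z,w):\Pi(z,w+u)<0\text{ for all }u\in S\}
\]
is an intersection of pseudoconvex open sets, and so it is pseudoconvex.

Choose $K_1$ large and then $K_2$ larger, and put
\[
\Omega=\{|z|^2+y^2<K_1^2,\ -K_2<x<G_1(z,y)\}.
\]
This is a bounded pseudoconvex domain. Its faces are graphs of class $C^{0,\alpha}$. Near its two edges $G_1$ is Lipschitz. There both adjacent faces are Lipschitz graphs in a common direction, obtained by tilting the inward $x$-direction slightly towards the axis of the cylinder. So $\partial\Omega$ is of class $C^{0,\alpha}$. Near $0$, after replacing $w$ by $-w$, the domain has the form \eqref{local}.

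\subsection*{The Cauchy sequence}
Put $t_j=j^\lambda2^{-j}$ and $T_j=c_3j^{1/\eta}2^{-j}$.

If $|z|<t_j^\beta$ and $w\in-t_j+S$, then $w\in S'$ and $|w|\ge t_j$. By \eqref{U0} and \eqref{Pi}, $\Pi(z,w)\le(Cm-c)t_j^\eta<0$ for small $m$. Fix such an $m$.

If $w\in D_{T_j}+S$, then $w\in S'$ or $|w|\le CT_j$. So $\Pi(a_j,w)\le(Cc_3^\eta-cm)j2^{-\eta j}<0$ for small $c_3$ and large $j$.

Thus, for large $j$,
\[
D_{t_j^\beta}\times\{-t_j\}\subset\Omega,\qquad\{a_j\}\times D_{T_j}\subset\Omega .
\]
Put $p_j=(a_j,-t_j)$. Join $p_j$ to $(a_{j+1},-t_j)$ in the $j$th horizontal disc, and then to $p_{j+1}$ in the $(j+1)$st vertical disc. This gives
\[
k_\Omega(p_j,p_{j+1})\le C\Bigl(\frac{a_j}{t_j^\beta}+\frac{t_j}{T_{j+1}}\Bigr)\le C\bigl(j^{-\lambda\beta}+j^{\lambda-1/\eta}\bigr).
\]
Since $\lambda\beta>1$ and $1/\eta-\lambda>1$, these distances are summable. So $(p_j)$ is a $k_\Omega$-Cauchy sequence. It converges to $0$, and $0\notin\Omega$ because $\Pi(0,0)=0$. This proves Theorem~\ref{Dthm}. \qed

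\end{document}
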